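\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathsf{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ulim}{\lim\nolimits_{\cU}}
\DeclareMathOperator{\cp}{Cap}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\allowdisplaybreaks

\title[Bernstein's formula on an arbitrary continuum]{Bernstein's asymptotic formula for Chebyshev polynomials on an arbitrary continuum}
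\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Bernstein's 1931 formula for the norms of weighted Chebyshev polynomials from the interval to every continuum in the plane. No smoothness, rectifiability or local connectedness is assumed. Asymptotically, a weight multiplies the Widom factors by its geometric mean and divides the polynomials by its normalized Szeg\H{o} function. Consecutive Widom factors are asymptotically equal, although the sequence need not converge. The same holds for orthogonal polynomials. When the equilibrium measure is absolutely continuous with respect to length, we compute the limit of the Widom factors. It equals $2$ for every Chebotarev set, which confirms a conjecture of Christiansen, Eichinger and Rubin.
\end{abstract}

\maketitle

\section{Introduction}

How small can a monic polynomial of large degree be on $[-1,1]$ when it is measured against a weight? S.\;N.\;Bernstein answered this question in the memoir \cite{bernstein30,bernstein31}. Below, $a_n\sim b_n$ means that $a_n/b_n\to1$.

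\begin{theorem}[Bernstein \cite{bernstein31}]\label{thm:bernstein}
Let $w(x)=w_0(x)\prod_{j=1}^{l}|x-z_j|^{s_j}$, where $z_j\in[-1,1]$, $s_j\in\bbR$, and $w_0$ is Riemann integrable and lies between two positive constants. Then, as $n\to\infty$,
\[
\min_{a_1,\dotsc,a_n}\sup_{x\in[-1,1]}w(x)\prod_{j=1}^n|x-a_j|\sim 2^{1-n}\exp\left\{\frac1\pi\int_{-1}^1\frac{\log w(x)}{\sqrt{1-x^2}}\,dx\right\}.
\]
\end{theorem}

The right-hand side is the unweighted minimum times the geometric mean of the weight. For Jacobi weights, Christiansen and Rubin \cite{CR} studied how this limit is approached. Their motivation came from the complex plane, since the Chebyshev problem on a symmetric star graph reduces to a Jacobi weighted problem on $[-1,1]$, see \cite{CER}. Most sets admit no such reduction, and the alternation theorem on which Bernstein relied is unavailable off the real line. We will show that his theorem nevertheless holds on every compact connected set.

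Let $\E\subset\bbC$ be a continuum, that is, a compact connected set with more than one point. Let $\Omega$ be the component of $\overline{\bbC}\setminus\E$ containing $\infty$, and put $\Delta=\{|u|>1\}\cup\{\infty\}$. We denote by $\Psi:\Delta\to\Omega$ the conformal map with $\Psi(u)=\cp(\E)u+O(1)$, and by $\Phi$ its inverse. The angular limits of $\Psi$ carry normalized Lebesgue measure $m$ on the unit circle $\T$ to the equilibrium measure $\omega$ of $\E$. For a weight $w:\E\to[0,\infty)$, the Widom factors are
\[
\cW_n(\E,w)=\min_P\frac{\sup_\E w|P|}{\cp(\E)^n},\qquad
\cW_{n,2}(\E,w)=\min_P\frac{\|wP\|_{L^2(\omega)}}{\cp(\E)^n},
\]
where $P$ runs through the monic polynomials of degree $n$. The minimizers are the Chebyshev polynomial $T_n^w$ and the orthogonal polynomial $Q_n^w$. We omit $w$ when $w=1$.

Faber \cite{faber} proved that $\cW_n(\E)\to1$ for analytic Jordan curves. Widom \cite{widom} treated weights on smooth curves, and for orthogonal polynomials also on smooth arcs. Curves with corners were reached only recently, by Mi\~na-D\'iaz, Rubin and Wennman \cite{MRW}. For arcs Widom expected the limit $2$, but circular arcs give smaller values \cite{TD}; their weighted theory is found in \cite{CERZ}. Alpan \cite{alpan} sharpened Widom's upper bound, and a corrected conjecture was stated by Christiansen, Simon and Zinchenko \cite[Conjecture 3.4]{CSZ}. Buchecker, Eichinger, Rubin and Wennman \cite{BERW} proved it for analytic arcs. All of these sets are piecewise smooth. For a general continuum there is Andrievskii's estimate $\cW_n(\E)=O(\log n)$ from \cite{andrievskii}, see also \cite[Open Problem 3.1]{CSZ}.

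We call $w$ \emph{admissible} if it is bounded, continuous at $\omega$-almost every point, and satisfies $w\geq|q|$ on $\E$ for some polynomial $q\not\equiv0$. Bernstein's weights with $s_j\ge0$ are admissible, and negative exponents are dealt with in Section \ref{sec:general}. If $\log h\in L^1(m)$, we let $\cO[h]$ be the outer function in $\Delta$ which has modulus $h$ on $\T$ and is positive at $\infty$. The Szeg\H{o} function and the geometric mean of $w$ are
\[
D_w=\cO[w\circ\Psi]\circ\Phi,\qquad S(w)=D_w(\infty)=\exp\left\{\int\log w\,d\omega\right\}.
\]
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\E$ be any continuum and let $w$ be admissible. Then, as $n\to\infty$,
\begin{equation}\label{eq:main-norms}
\cW_n(\E,w)\sim S(w)\,\cW_n(\E)\quad\text{and}\quad \cW_{n+1}(\E)\sim\cW_n(\E).
\end{equation}
A compact subset of $\Omega$ contains no zeros of $T_n^w$ once $n$ is large, and uniformly on such a set
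\begin{equation}\label{eq:main-pols}
\frac{T_n^w}{T_n}\to\frac{S(w)}{D_w}\quad\text{and}\quad\frac{T_{n+1}}{\Phi\,T_n}\to\cp(\E).
\end{equation}
The same statements hold for $\cW_{n,2}$ and $Q_n^w$.
\end{theorem}

Since $\cW_n([-1,1])=2$, the first relation is Bernstein's formula when $\E=[-1,1]$. It applies equally to trees, snowflakes, connected Julia sets and the Mandelbrot set. Its relative form cannot be avoided, because $\cW_n(\E)$ may diverge even for a Jordan domain (Section \ref{sec:remaining}).

To describe the polynomials themselves, we split the circle into two parts. Let $A$ be the set of $\xi\in\T$ at which $\Psi'$ has a finite non-zero angular limit, and let $B=\T\setminus A$. In view of McMillan's twist theorem \cite{mcmillan}, we speak of \emph{cone points} and \emph{twist points}, respectively. For $\xi\in A$ there is at most one other point $\xi^*\in A$ with $\Psi(\xi^*)=\Psi(\xi)$. Let $A_2$ be the set where $\xi^*$ exists, and define
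\[
p(\xi)=\frac{|\Psi'(\xi^*)|}{|\Psi'(\xi)|+|\Psi'(\xi^*)|}\quad\text{on }A_2,\qquad p(\xi)=1\quad\text{on }\T\setminus A_2.
\]
Thus $p(\xi)$ is the share of the equilibrium measure at $\Psi(\xi)$ that comes from the side $\xi$.

\begin{theorem}\label{thm:structure}
There is an absolute constant $c>0$ with the following property. Given a continuum $\E$ and an increasing sequence of integers, there are a subsequence and a measurable function $\rho$ on $\T$, with $\rho=p$ on $A$ and $c\le\rho\le1$ on $B$, such that along the subsequence
\begin{equation}\label{eq:structure}
\cW_{n+k}(\E,w)\to\frac1{G(\infty)},\qquad
\frac{T_{n+k}^w}{(\cp(\E)\Phi)^{n+k}}\to\frac{G\circ\Phi}{G(\infty)},\qquad G=\cO\Big[\frac{\rho}{w\circ\Psi}\Big],
\end{equation}
for every admissible $w$ and every integer $k\ge0$. The convergence is locally uniform in $\Omega$. The same holds for $\cW_{n,2}$ and $Q_n^w$ with a function $\rho$ satisfying $\rho=\sqrt p$ on $A$ and $c\le\rho\le1$ on $B$.
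\end{theorem}

If $m(B)=0$, then $\rho$ is known and no subsequence is needed. This happens exactly when $\omega$ is absolutely continuous with respect to length (see the appendix). By a theorem of Bishop and Jones \cite[Theorem 1]{BJ}, it is enough that countably many rectifiable curves cover $\E$.

\begin{corollary}\label{cor:limit}
Suppose that $m(B)=0$ and let $\Lambda(\E)=\exp\{-\int\log p\,dm\}$. For every admissible $w$,
\[
\lim_{n\to\infty}\cW_n(\E,w)=\Lambda(\E)S(w)\quad\text{and}\quad\lim_{n\to\infty}\cW_{n,2}(\E,w)^2=\Lambda(\E)S(w)^2.
\]
Moreover, $1\le\Lambda(\E)\le2$. The value $1$ occurs if and only if $p=1$ a.e., and the value $2$ if and only if $p=1/2$ a.e.
\end{corollary}

For a tree of analytic arcs, $p=1/2$ says that the two normal derivatives of the Green's function agree. This is Stahl's $S$-property. It holds for every Chebotarev set, meaning the continuum of least capacity through finitely many given points, and in particular for every connected polynomial preimage of an interval, see \cite[Section 2]{CER}. Hence $\cW_n(\E)\to2$ for all these sets. For preimages under Shabat polynomials this was conjectured by Christiansen, Eichinger and Rubin \cite{CER}. The corollary also shows that such a tree must have the $S$-property for the limit to be $2$, as predicted in \cite{CER,CERZ}.

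We do not construct nearly minimal polynomials. Instead we take limits both of polynomials and of the measures that annihilate them, and prove pointwise inequalities for these limits on $\T$. At cone points the inequalities come from magnifying the set. At twist points we never compute the best constant $\rho$. We use peak interpolation to show that one and the same constant governs the extremal problem and its dual. Duality also underlies the extremal signatures in \cite{BERW}, and our final $H^1$ argument follows the solution given there of the limiting extremal problem on an arc. The use of mutually singular harmonic measures to produce analytic functions goes back to Browder and Wermer \cite{BW}.

\section{Polynomials and their annihilating measures}\label{sec:dual}

After a dilation we may assume from now on that $\cp(\E)=1$. We write $H^r$ for the Hardy spaces of $\Delta$ and $\|\cdot\|_r$ for the norm of $L^r(m)$. A function on $\E$ is also viewed as a function on $\T$, by composition with $\Psi$.

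Let $\cA_n$ be the set of complex measures on $\E$ that annihilate all polynomials of degree less than $n$. For $\nu\in\cA_n$, the function
\[
K_n[\nu](u)=u^{n+1}\Psi'(u)\int\frac{d\nu(\zeta)}{\Psi(u)-\zeta}
\]
is analytic in $\Delta$, including at $\infty$. By Cauchy's formula, for every polynomial $P$ and every $r>1$,
\begin{equation}\label{eq:cauchy}
\int P\,d\nu=\int_\T(r\xi)^{-n}P(\Psi(r\xi))\,K_n[\nu](r\xi)\,dm(\xi).
\end{equation}
The compactness we need comes from the next estimate. Its proof uses the Schwarz lemma in the spirit of \O yma's proof of the Hayman--Wu theorem \cite{oyma}.

\begin{lemma}\label{lem:H1}
There are absolute constants $a>0$ and $C\ge1$ such that
\[
\int_\T|K_n[\nu](r\xi)|\,dm(\xi)\le C\|\nu\|\qquad\text{for } n\ge1,\ \nu\in\cA_n,\ r\ge e^{a/n}.
\]
\end{lemma}

\begin{proof}
For $t>0$ let $\Gamma_t=\Psi(e^t\T)$ and $I_t(f)=\frac1{2\pi}\int_{\Gamma_t}|f||dz|$. Let $D$ be the interior of $\Gamma_{2t}$. For $\zeta\in D$, let $\varphi_\zeta$ map $D$ conformally onto the unit disk with $\varphi_\zeta(\zeta)=0$, and put $g_\zeta=-\log|\varphi_\zeta|$. The potential $\int\log|\zeta-\Psi(e^t\xi)|\,dm(\xi)$ equals $t$ inside $\Gamma_t$ and $\log|\Phi(\zeta)|$ outside. In particular it equals $2t$ on $\partial D$, so
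\[
\int g_\zeta(\Psi(e^t\xi))\,dm(\xi)=2t-\int\log|\zeta-\Psi(e^t\xi)|\,dm(\xi)\le t.
\]
The function $x\mapsto\varphi_\zeta(\Psi(e^x\xi))$ maps $|x-t|<t$ into the unit disk. By the Schwarz--Pick lemma, its derivative at $x=t$ has modulus at most $(1-|\varphi_\zeta|^2)/t\le2g_\zeta/t$. If $\zeta\in\E$, then $g_\zeta(\Psi(e^x\xi))$ is positive and harmonic in $|x-t|<t$, so its gradient at $x=t$ is also at most $2g_\zeta/t$. Integrating in $\xi$, we get
\begin{equation}\label{eq:two}
I_t(\varphi_\zeta')\le2\quad(\zeta\in D),\qquad I_t(\varphi_\zeta'/\varphi_\zeta)\le2\quad(\zeta\in\E).
\end{equation}

Fix one of these maps, say $\varphi$, and let $\sigma$ be arc length on $\varphi(\Gamma_t)$. The first bound says that
\[
\sup_{|\alpha|<1}\int\frac{1-|\alpha|^2}{|1-\bar\alpha v|^2}\,d\sigma(v)\le4\pi.
\]
By Carleson's theorem \cite[Theorem II.3.9 and Lemma VI.3.3]{garnett}, the Hardy space $H^1$ of the unit disk then embeds in $L^1(\sigma)$ with an absolute constant. Applying this to $(f_0\circ\varphi^{-1})(\varphi^{-1})'$ gives an absolute $C_1\ge1$ such that $I_t(f_0)\le C_1I_{2t}(f_0)$ for all $f_0$ analytic on $\overline D$.

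Now let $f(z)=\int(z-\zeta)^{-1}d\nu(\zeta)$ and $f_1=\int(\varphi_\zeta'/\varphi_\zeta)\,d\nu(\zeta)$. The poles of the two kernels cancel, so $f_0=f-f_1$ extends analytically to $\overline D$. From \eqref{eq:two} and $I_{2t}(\varphi_\zeta'/\varphi_\zeta)=1$ we obtain
\[
I_t(f)\le2\|\nu\|+C_1\big(I_{2t}(f)+\|\nu\|\big).
\]
The quantity $e^{nt}I_t(f)$ is the mean of $|K_n[\nu]|$ over $|u|=e^t$. It is non-increasing in $t$, so $I_{2t}(f)\le e^{-nt}I_t(f)$. Choosing $t=a/n$ with $e^a=2C_1$, we find that $I_t(f)\le2(2+C_1)\|\nu\|$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:bounded}
Let $c=e^{-a}/C$. There are polynomials $P_n(z)=cz^n+\dotsb$ such that $|P_n|\le1$ on $\E$ and $u^{-n}P_n(\Psi(u))\to c$ locally uniformly in $\Delta$.
\end{lemma}

\begin{proof}
Let $\Pi_n$ be the polynomial part of $\Phi^n$ and let $l=\lceil n/2\rceil$. Since $\Pi_n(\Psi(u))=u^n+O(1/u)$, formula \eqref{eq:cauchy} with $r=e^{a/l}$ gives, for $\nu\in\cA_l$,
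\[
\left|\int\Pi_n\,d\nu\right|=\left|\int_\T(r\xi)^{n-l}K_l[\nu](r\xi)\,dm(\xi)\right|\le e^aC\|\nu\|.
\]
By the Hahn--Banach theorem, there is a polynomial $q$ of degree less than $l$ such that $P_n=c(\Pi_n-q)$ is bounded by $1$ on $\E$. The functions $u^{-n}P_n(\Psi(u))-c$ are uniformly bounded in $\Delta$ and vanish at $\infty$ to order greater than $n-l$. Hence they tend to zero.
\end{proof}

Together with Jensen's inequality, this shows that for admissible $w$,
\begin{equation}\label{eq:apriori}
S(w)\le\cW_{n,2}(\E,w)\le\cW_n(\E,w)\le c^{-1}\sup w.
\end{equation}

We have to take limits of uncountably many sequences at once. We therefore fix a free ultrafilter $\cU$ on the positive integers and write $\ulim$ for the limit along it. Every sequence in a compact Hausdorff space has such a limit. Limits of measures are taken in the weak-star sense.

A \emph{polynomial sequence} is a sequence of polynomials $P_n$ that is bounded in $L^2(\omega)$ and satisfies $\deg P_n\le n+d$ for some fixed $d$. A \emph{dual sequence} is a sequence $\nu_n\in\cA_n$ with $\sup\|\nu_n\|<\infty$. Their \emph{symbols} are
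\[
F(u)=\ulim u^{-n}P_n(\Psi(u))\quad\text{and}\quad K(u)=\ulim K_n[\nu_n](u).
\]
Both limits are locally uniform in $1<|u|<\infty$, and the first also holds weakly in $L^2(m)$. We have $u^{-d}F\in H^2$, and $K\in H^1$ by Lemma \ref{lem:H1}. If $FK\in L^1(m)$, then $u^{-d}FK\in H^1$ by Smirnov's theorem, and \eqref{eq:cauchy} gives
\begin{equation}\label{eq:pairing}
\ulim\int P_n\,d\nu_n=\int_\T FK\,dm.
\end{equation}
Note that for any fixed polynomial $q$, the sequence $(qP_n)$ is a polynomial sequence with symbol $qF$.

The next lemma collects what we need about the boundary of $\Omega$. It is assembled from classical theorems, and we postpone the proof to the appendix. For a function $f$ on $\T$, put $f^*(\xi)=f(\xi^*)$ on $A_2$ and $f^*=0$ elsewhere. We also write
\[
b(\xi)=\xi\Psi'(\xi),\qquad\psi_{n,\xi}(x)=\frac{n\big(\Psi(\xi e^{x/n})-\Psi(\xi)\big)}{b(\xi)}\qquad(\xi\in A,\ \Re x>0),
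\]
and $\chi(\xi)=\xi^*/\xi$ for $\xi\in A_2$.

\begin{lemma}\label{lem:pieces}
For every measurable $f\ge0$ on $\T$,
\begin{equation}\label{eq:sides}
\int(f+f^*)\,dm=\int\frac fp\,dm.
\end{equation}
There is a family of compact subsets of $\T$, called pieces, such that compact subsets of pieces are pieces, countably many pieces cover almost all of $\T$, and every piece $X$ has the following properties.
\begin{enumerate}
\item[(a)] $X$ lies in one of the sets $A\setminus A_2$, $A_2$, $B$. On $X$, both $\Psi$ and $p$ are continuous and $\Psi$ is injective. Moreover, $\int_{\Psi(X)}f\,d\omega=\int_X(f/p)\,dm$ for all Borel functions $f\ge0$ on $\E$.
\item[(b)] If $X\subset A$, then $b$ is continuous and $\Psi$ is bi-Lipschitz on $X$. We have $\psi_{n,\xi}(x)\to x$, uniformly for $\xi\in X$ and $x$ in compact subsets of $\Re x>0$. Uniformly for $\xi,\xi e^{is}\in X$,
\[
\Psi(\xi e^{is})=\Psi(\xi)+isb(\xi)+o(s)\qquad\text{as }s\to0.
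\]
\item[(c)] If $X\subset A_2$, then in the same sense $\chi(\xi e^{is})=\chi(\xi)\exp\{-is/p(\xi)+o(s)\}$.
\item[(d)] Suppose that $X\subset B$. Let $v$ be positive and continuous on $\E$, and let $h\in C(X)$ satisfy $|h|<v\circ\Psi$. For every $\varepsilon>0$ there is a polynomial $q$ with $|q|<v$ on $\E$ and $|q\circ\Psi-h|<\varepsilon$ on $X$.
\end{enumerate}
\end{lemma}

Taking $f=1$ in \eqref{eq:sides} shows that $1/p$, and hence $\log p$, is integrable. For a finite positive measure $\mu$ on $\E$, we let $\mu'$ be the density of its absolutely continuous part with respect to $\omega$. For measurable $h\ge0$ on $\T$,
\begin{equation}\label{eq:density}
\int_Xh\,dm\le\mu(\Psi(X))\ \text{ for all pieces }X\quad\Longrightarrow\quad ph\le\mu'\ \text{ a.e.}
\end{equation}
Indeed, the singular part of $\mu$ is carried by an $\omega$-null set. If $\Psi(X)$ avoids that set, then $\mu(\Psi(X))=\int_X(\mu'/p)\,dm$ by (a). Every set of positive measure contains such a piece $X$ of positive measure.

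\section{The case of cone points}\label{sec:cone}

Where $\E$ is visible from two sides, a polynomial has two descriptions. They differ by the factor $\chi^n$, which essentially has only negative frequencies.

\begin{lemma}\label{lem:osc}
If $h\in L^1(A_2)$, then $\int_{A_2}hG\chi^n\,dm\to0$ as $n\to\infty$, uniformly for $G$ in the unit ball of $H^\infty$.
\end{lemma}

\begin{proof}
By density, we may assume that $h$ is bounded and vanishes off a piece $X\subset A_2$. Put $h_n=h\chi^n$. By (c) and the continuity of translation in $L^1$, for each fixed $s\in\bbR$,
\[
\int_\T\big|h_n(\xi e^{is/n})-e^{-is/p(\xi)}h_n(\xi)\big|\,dm(\xi)\to0.
\]
Choose a Schwartz function $\kappa$ such that $\int\kappa(s)e^{iys}\,ds$ vanishes for $y\ge0$ and equals $1$ for $-\max_X(1/p)\le y\le-1$. Let $\tilde h_n(\xi)=\int\kappa(s)h_n(\xi e^{is/n})\,ds$. Dominated convergence gives $\|\tilde h_n-h_n\|_1\to0$. The Fourier coefficients of $\tilde h_n$ with non-negative index vanish, and so do those of $G$ with positive index. Hence $\int\tilde h_nG\,dm=0$.
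\end{proof}

\begin{proposition}\label{prop:cone-primal}
\leavevmode
\begin{enumerate}
\item Let $w$ be positive and continuous, and let $(P_n)$ be a polynomial sequence with $w|P_n|\le1$ on $\E$. Then its symbol satisfies $w(|F|+|F^*|)\le1$ a.e.
\item Let $(f_n)$ be bounded in $L^2(\omega)$. Let $\mu=\ulim|f_n|^2\omega$, and let $F=\ulim\xi^{-n}f_n$ weakly in $L^2(m)$. Then $|F|^2+|F^*|^2\le\mu'$ a.e.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The functions $F_n=\xi^{-n}P_n$ satisfy $w|F_n|\le1$ and tend to $F$ weak-star along $\cU$. This settles the claim off $A_2$. On $A_2$ we have $F_n=\chi^nF_n^*$ and $\chi^*=1/\chi$, so
\[
F_n\chi^{jn}=\big(F_n\chi^{-(j+1)n}\big)^*,\qquad j\in\mathbb Z.
\]
The map $f\mapsto f^*$ is weak-star continuous by \eqref{eq:sides}. Lemma \ref{lem:osc}, applied with $G=u^{-d}F_n$, therefore shows that the weak-star limit of $F_n\chi^{jn}$ is $0$ for $j\ge1$ and for $j\le-2$. It is $F$ for $j=0$ and $F^*$ for $j=-1$. The lemma also gives $\chi^{jn}\to0$ for $j\ne0$.

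Let $\tau(y)=\sum\tau_jy^j$ be a non-negative trigonometric polynomial with $\tau_0=1$. Passing to the limit in $w|F_n\tau(\chi^n)|\le\tau(\chi^n)$, we obtain $w|F+\tau_{-1}F^*|\le1$ a.e.\ on $A_2$. Countably many rotated Fej\'er kernels give values $\tau_{-1}$ that accumulate at every point of $\T$, and the claim follows.

(2) Let $X$ be a piece on which $F$ and $F^*$ are bounded. Put $Z_n=\xi^n(F+\chi^nF^*)$, where the second term is absent off $A_2$. By \eqref{eq:sides} and (a), the map $f\mapsto f^*$ is bounded from $L^2(m)$ to $L^2(X)$. On $A_2$ we have $\xi^{-n}\chi^{-n}f_n=(\xi^{-n}f_n)^*$, and $\chi^n\to0$ weak-star. Consequently
\[
\ulim\int_X\frac{f_n\overline{Z_n}}p\,dm=\ulim\int_X\frac{|Z_n|^2}p\,dm=\int_X\frac{|F|^2+|F^*|^2}p\,dm.
\]
By the Cauchy--Schwarz inequality and (a), this number is at most $\ulim\int_{\Psi(X)}|f_n|^2d\omega\le\mu(\Psi(X))$. The bound extends to all pieces by exhaustion, and \eqref{eq:density} applies.
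\end{proof}

For dual sequences we need a rational substitute for the Fej\'er kernel.

\begin{lemma}\label{lem:kernel}
For every $\varepsilon>0$ there is a finite sum $R(y)=\sum_j\sigma_j/(x_j-y)$, with real $x_j>a$, such that
\[
\sum_j\sigma_j=0,\qquad\sum_j\sigma_je^{-x_j}=1,\qquad\frac1{2\pi}\int_\bbR|R(y+is)|\,ds\le1+\varepsilon\quad\text{for }\Re y\le0.
\]
\end{lemma}

\begin{proof}
The function $R_0(y)=(e^y-1)/y$ lies in $H^2$ of the left half-plane, and $R_0(is)^2e^{-is}=|R_0(is)|^2$ has integral $2\pi$. As $x$ runs through any interval in $(a,\infty)$, the reproducing kernels $1/(x-y)$ span a dense subspace of this $H^2$. Approximate $R_0$ by two such linear combinations, with poles in disjoint intervals, and let $R$ be their product. Then $R$ has simple poles, is $O(y^{-2})$ at infinity, and is close to $R_0^2$ in $H^1$ of the half-plane. By the residue theorem, $\sum\sigma_je^{-x_j}=\frac1{2\pi}\int R(is)e^{-is}ds$, which is close to $1$. It remains to divide $R$ by this number.
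\end{proof}

\begin{proposition}\label{prop:cone-dual}
Let $(\nu_n)$ be a dual sequence with symbol $K$.
\begin{enumerate}
\item If $\mu=\ulim|\nu_n|$, then $p|K|\le\mu'$ a.e.\ on $A$.
\item Suppose that $\nu_n=g_n\omega$ with $(g_n)$ bounded in $L^2(\omega)$, and let $\gamma=\ulim\xi^ng_n$ weakly in $L^2(m)$. Then $pK=\gamma$ a.e.\ on $A$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a piece $X\subset A$, a number $\varepsilon>0$, and $R$ as in Lemma \ref{lem:kernel}. Implied constants may depend on these and on the sequence $(\nu_n)$. For $\xi\in X$ and $\zeta\in\E$, put
\[
y=y_n(\xi,\zeta)=n(\zeta-\Psi(\xi))/b(\xi).
\]
Since $\zeta\notin\Omega$, the function $\psi_{n,\xi}$ omits the value $y$. By (b) and Rouch\'e's theorem, a given compact subset of the right half-plane contains none of the points $y_n(\xi,\zeta)$ once $n$ is large. In particular $y$ stays away from the poles $x_j$. Hence, uniformly in $\xi$ and $\zeta$,
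\begin{equation}\label{eq:kernel-est}
R(y)=\frac{O(1)}{(1+|y|)^2},\qquad\sum_j\frac{\sigma_j}{\psi_{n,\xi}(x_j)-y}=R(y)+\frac{o(1)}{(1+|y|)^2}.
\end{equation}

We first estimate $J_n(\zeta)=n\int_X|R(y)|\,dm(\xi)$. Choose $\eta\in X$ with $\Psi(\eta)$ as close to $\zeta$ as possible. Let $\delta_n(\zeta)=n\dist(\zeta,\Psi(X))$, and write $\xi=\eta e^{is/n}$ with $|s|\le\pi n$. Since $|\Psi(\xi)-\Psi(\eta)|\le2|\zeta-\Psi(\xi)|$ and $\Psi$ is bi-Lipschitz on $X$, we have $|s|+\delta_n(\zeta)=O(|y|)$. Therefore
\begin{equation}\label{eq:tail}
n\int_X\frac{dm(\xi)}{(1+|y|)^2}=\frac{O(1)}{1+\delta_n(\zeta)}.
\end{equation}
Let $\zeta=\zeta_n$ vary with $n$. If $\delta_n(\zeta_n)\to\infty$, then $J_n(\zeta_n)\to0$. If $\delta_n(\zeta_n)$ is bounded, we may pass to a subsequence along which $y_n(\eta,\zeta_n)\to y_0$, and necessarily $\Re y_0\le0$. By (b), $y_n(\xi,\zeta_n)=y_0-is+o(1)$ for bounded $s$. As $n\,dm=ds/2\pi$ and $R(y)=O((1+|s|)^{-2})$, Lemma \ref{lem:kernel} gives $J_n(\zeta_n)\le1+\varepsilon+o(1)$. We conclude that
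\begin{equation}\label{eq:J}
\limsup_{n\to\infty}\,\sup_\E J_n\le1+\varepsilon,
\end{equation}
and that $J_n\to0$ uniformly outside any neighborhood of $\Psi(X)$.

Next, write $K_n=K_n[\nu_n]$ and
\[
\widetilde K_n(u)=\sum_j\sigma_je^{-x_j}K_n(ue^{x_j/n}).
\]
These functions tend to $K$ along $\cU$, locally uniformly in $\Delta$. Since $x_j>a$, they are bounded in $H^1$ by Lemma \ref{lem:H1}. The definition of $K_n$ can be rewritten as
\[
\frac{e^{-x}K_n(\xi e^{x/n})}{\psi_{n,\xi}'(x)}=n\xi^n\int\frac{d\nu_n(\zeta)}{\psi_{n,\xi}(x)-y}.
\]
Here $\psi_{n,\xi}'(x_j)\to1$ uniformly on $X$. Lemma \ref{lem:H1}, \eqref{eq:kernel-est} and \eqref{eq:tail} thus show that
\begin{equation}\label{eq:representation}
\widetilde K_n(\xi)=n\xi^n\int R(y)\,d\nu_n(\zeta)+r_n(\xi),\qquad\int_X|r_n|\,dm\to0.
\end{equation}

To pass to the limit on $X$ we truncate. Given $\delta>0$, let $\Theta_n=\cO[\min(1,L/|\widetilde K_n|)]$, where $L$ is so large that for all $n$
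\[
\|1-\Theta_n\|_2^2\le2-2\Theta_n(\infty)\le2\|\widetilde K_n\|_1/L\le\delta^2.
\]
The limit $\Theta=\ulim\Theta_n$ satisfies $|\Theta|\le1$ and $\|1-\Theta\|_2\le\delta$. Since $|\Theta_n\widetilde K_n|\le L$,
\begin{equation}\label{eq:truncation}
\ulim\Theta_n\widetilde K_n=\Theta K\ \text{ weak-star in }L^\infty(m),\qquad\|\Theta K-K\|_1\to0\ \text{ as }\delta\to0.
\end{equation}

(1) By \eqref{eq:truncation}, \eqref{eq:representation} and the estimates for $J_n$,
\[
\int_X|K|\,dm\le\ulim\int_X|\widetilde K_n|\,dm\le\ulim\int J_n\,d|\nu_n|\le(1+\varepsilon)\mu(\Psi(X)).
\]
Let $\varepsilon\to0$ and apply \eqref{eq:density}.

(2) By \eqref{eq:tail}, $J_n\to0$ boundedly on $\E\setminus\Psi(X)$. The Cauchy--Schwarz inequality shows that this set contributes $o(1)$ in $L^1(X)$ to \eqref{eq:representation}. By (a), what remains of the main term is
\[
M_n(\xi)=n\xi^n\int_XR\big(y_n(\xi,\Psi(\eta))\big)\frac{g_n(\eta)}{p(\eta)}\,dm(\eta).
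\]
The kernel is $O(n(1+n|\xi-\eta|)^{-2})$, so $(M_n)$ is bounded in $L^2(X)$. It follows that $\int_X\Theta_n\widetilde K_n\,dm=\int_XM_n\,dm+O(\delta)+o(1)$, and \eqref{eq:truncation} gives $\int_XK\,dm=\ulim\int_XM_n\,dm$. At every density point $\eta$ of $X$, property (b) yields the bounded convergence
\[
n\int_X(\xi/\eta)^nR\big(y_n(\xi,\Psi(\eta))\big)\,dm(\xi)\to\frac1{2\pi}\int_\bbR e^{is}R(-is)\,ds=\sum_j\sigma_je^{-x_j}=1.
\]
By Fubini's theorem, $\int_XK\,dm=\int_X(\gamma/p)\,dm$. This holds for every piece $X\subset A$, which proves (2).
\end{proof}

\section{The case of twist points}\label{sec:twist}

At twist points there is no model set to compare with. On the other hand, property (d) lets us localize the pairing \eqref{eq:pairing} with polynomials that do not depend on $n$.

\begin{lemma}\label{lem:twist}
Let $(P_n)$ be a polynomial sequence and $(\nu_n)$ a dual sequence, with symbols $F$ and $K$. Suppose that $FK\in L^1(m)$ and $\sup\|P_n\nu_n\|<\infty$. If $\mu=\ulim|P_n\nu_n|$, then $|FK|\le\mu'$ a.e.\ on $B$.
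\end{lemma}

\begin{proof}
Let $X\subset B$ be a piece, and let $h\in C(X)$ satisfy $|h|<1$. Put
\[
v_l(z)=\max\{1/l,\,1-l\dist(z,\Psi(X))\}.
\]
By (d) there are polynomials $q_l$ with $|q_l|<v_l$ on $\E$ and $|q_l-h|<1/l$ on $X$. Applying \eqref{eq:pairing} to $(q_lP_n)$ gives
\[
\left|\int_\T q_lFK\,dm\right|\le\int v_l\,d\mu.
\]
Since $p=1$ on $B$, property (a) shows that $\Psi^{-1}(\Psi(X))\setminus X$ is a null set. Letting $l\to\infty$, we therefore get $|\int_XhFK\,dm|\le\mu(\Psi(X))$. Take the supremum over $h$ and apply \eqref{eq:density}.
\end{proof}

We can now define the function $\rho$ of Theorem \ref{thm:structure}. It depends on $\cU$ but not on the weight.

\begin{proposition}\label{prop:sup}
There is a function $\rho$, with $\rho=p$ on $A$ and $c\le\rho\le1$ on $B$, such that the following holds for every positive continuous $w$.
\begin{enumerate}
\item The symbol of a polynomial sequence with $w|P_n|\le1$ on $\E$ satisfies $\|wF/\rho\|_1\le1$.
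\item The symbol of a dual sequence satisfies $\|\rho K/w\|_1\le\ulim\int w^{-1}d|\nu_n|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the symbols $F$ of all polynomial sequences with $|P_n|\le1$ on $\E$. On $B$, let $\rho$ be the least upper bound of the functions $|F|$ in the lattice $L^\infty(B)$. Clearly $\rho\le1$, and $\rho\ge c$ by Lemma \ref{lem:bounded}.

(1) Let $X\subset B$ be a piece and let $\varepsilon>0$. By (d) there is a polynomial $q$ with $|q|<w$ on $\E$ and $|q|>(1-\varepsilon)w$ on $X$. Then $|qP_n|\le1$ on $\E$, so $|qF|\le\rho$ a.e.\ on $B$. It follows that $w|F|\le\rho$ a.e.\ on $B$. On $A$, \eqref{eq:sides} and Proposition \ref{prop:cone-primal}(1) give
\[
\int_A\frac{w|F|}p\,dm=\int_Aw(|F|+|F^*|)\,dm\le m(A).
\]
Hence $\|wF/\rho\|_1\le m(A)+m(B)=1$.

(2) Let $\mu=\ulim|\nu_n|$. By Lemma \ref{lem:twist}, $|FK|\le\mu'$ a.e.\ on $B$ for each $F$ in the definition of $\rho$. Thus $\rho|K|\le\mu'$ a.e.\ on $B$. The same inequality holds on $A$ by Proposition \ref{prop:cone-dual}(1). Divide by $w$ and integrate.
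\end{proof}

The counterpart for orthogonal polynomials reads as follows.

\begin{proposition}\label{prop:L2}
There is a function $\rho$, with $\rho=\sqrt p$ on $A$ and $c\le\rho\le1$ on $B$, such that the following holds for every positive continuous $w$.
\begin{enumerate}
\item The symbol of a polynomial sequence satisfies $\|wF/\rho\|_2\le\ulim\|wP_n\|_{L^2(\omega)}$.
\item The symbol of a dual sequence $\nu_n=g_n\omega$, with $(g_n)$ bounded in $L^2(\omega)$, satisfies $\|\rho K/w\|_2\le\ulim\|g_n/w\|_{L^2(\omega)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a polynomial sequence put $\mu=\ulim|P_n|^2\omega$. By Proposition \ref{prop:cone-primal}(2), $|F|^2+|F^*|^2\le\mu'$. On $B$, let $\rho$ be the least upper bound of $|F|/\sqrt{\mu'}$ over all polynomial sequences, with $0/0=0$. Then $c\le\rho\le1$ as before. Part (1) follows by integration, using the definition of $\rho$ on $B$ and \eqref{eq:sides} on $A$.

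For (2), put $\lambda=\ulim|g_n|^2\omega$ and let $\gamma$ be as in Proposition \ref{prop:cone-dual}. Proposition \ref{prop:cone-primal}(2), applied to $\overline{g_n}$, gives $|\gamma|^2+|\gamma^*|^2\le\lambda'$. Since $pK=\gamma$ on $A$,
\[
\int_A\frac{p|K|^2}{w^2}\,dm=\int_A\frac{|\gamma|^2+|\gamma^*|^2}{w^2}\,dm\le\int_A\frac{\lambda'}{w^2}\,dm.
\]
It remains to show that $\rho^2|K|^2\le\lambda'$ a.e.\ on $B$. Suppose first that $FK\in L^1(m)$. Lemma \ref{lem:twist} and the inequalities $2|P_ng_n|\le s|P_n|^2+|g_n|^2/s$, for rational $s>0$, yield
\begin{equation}\label{eq:CS}
|FK|^2\le\mu'\lambda'\quad\text{a.e.\ on }B.
\end{equation}
This applies to the sequence in Lemma \ref{lem:bounded}, for which $F=c$ and $\mu'\le1$. Hence $K\in L^2(B)$. For any polynomial sequence we also have $\int_A|FK|\,dm=\int_A(|F\gamma|+|F^*\gamma^*|)\,dm\le\int\sqrt{\mu'\lambda'}\,dm$. So $FK$ is always integrable, and \eqref{eq:CS} always holds. The definition of $\rho$ now gives the claim.
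\end{proof}

\section{The general case}\label{sec:general}

We now combine the two inequalities in each of the last two propositions.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:structure}]
We first prove \eqref{eq:structure} along $\cU$, with $\rho$ from Proposition \ref{prop:sup}. Fix $k\ge0$ and an admissible weight $w\ge|q|$. By \eqref{eq:apriori}, $\cW=\ulim\cW_{n+k}(\E,w)$ is finite and positive. Put
\[
P_n=\frac{T_{n+k}^w}{\cW_{n+k}(\E,w)},\qquad F_n(u)=u^{-n-k}P_n(\Psi(u)).
\]
The functions $F_n\cO[w]$ lie in the unit ball of $H^2$. Hence $F=\ulim F_n$ exists locally uniformly and belongs to the Smirnov class, and $F(\infty)=1/\cW$. We must show that $F=G$.

Let $v=w/|q|$, with $v=1$ at the zeros of $q$. Then $v\ge1$, and $v$ is continuous $\omega$-a.e. Approximating its lower semicontinuous regularization, we find continuous functions $1\le v_j\le v$ that increase to $v$ $\omega$-a.e. Since $v_j|qP_n|\le1$ on $\E$, the sequence $(qP_n)$ is a polynomial sequence. Its symbol is $u^kqF$, so Proposition \ref{prop:sup}(1) gives $\|v_jqF/\rho\|_1\le1$. Letting $j\to\infty$, and using that $G$ is outer, we obtain
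\begin{equation}\label{eq:lower}
F/G\in H^1,\qquad\|F/G\|_1\le1.
\end{equation}

Similarly, there are positive continuous functions $w_j\ge w$ that decrease to $w$ $\omega$-a.e. Fix $j$. On polynomials of degree at most $n+k$, normed by $\sup w_j|P|$, the coefficient of $z^{n+k}$ is a functional of norm $1/\cW_{n+k}(\E,w_j)$. The Hahn--Banach theorem provides $\nu_n\in\cA_{n+k}$ with
\[
\int z^{n+k}\,d\nu_n=1,\qquad\int\frac{d|\nu_n|}{w_j}=\frac1{\cW_{n+k}(\E,w_j)}\le\frac1{\cW_{n+k}(\E,w)}.
\]
This is a dual sequence. Its symbol $K$ satisfies $u^kK\in H^1$ and $(u^kK)(\infty)=1$. With $G_j=\cO[\rho/w_j]$, Proposition \ref{prop:sup}(2) gives $G_j(\infty)\le\|G_jK\|_1\le1/\cW$. Letting $j\to\infty$, we get
\begin{equation}\label{eq:upper}
G(\infty)\le F(\infty).
\end{equation}
By \eqref{eq:lower} and \eqref{eq:upper}, the $H^1$ function $F/G$ has norm at most $1$ and mean value at least $1$. It is therefore non-negative on $\T$, hence identically $1$. This proves \eqref{eq:structure} along $\cU$.

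For orthogonal polynomials we argue in the same way, with Proposition \ref{prop:L2} and the inequality $\|\cdot\|_1\le\|\cdot\|_2$. Now $P_n=Q_{n+k}^w/\cW_{n+k,2}(\E,w)$, and $\|v_jqP_n\|_{L^2(\omega)}\le1$ leads to \eqref{eq:lower}. For \eqref{eq:upper} we use $\nu_n=g_n\omega$ with
\[
g_n=w_j^2\,\overline{Q_{n+k}^{w_j}}\big/\cW_{n+k,2}(\E,w_j)^2.
\]
By orthogonality, $\nu_n\in\cA_{n+k}$ and $\int z^{n+k}d\nu_n=1$, while $\|g_n/w_j\|_{L^2(\omega)}=1/\cW_{n+k,2}(\E,w_j)$.

Since $G=\cO[\rho]/\cO[w]$ has no zeros, we may form quotients in \eqref{eq:structure}, and the factor $\cO[\rho]$ cancels. Thus all assertions of Theorem \ref{thm:main} hold along $\cU$, with limits that do not depend on $\cU$. Every infinite set of positive integers belongs to some free ultrafilter, so the assertions hold as $n\to\infty$.

Finally, any increasing sequence of integers has a subsequence along which $\cW_n(\E)$ and $T_n/\Phi^n$ converge. An ultrafilter containing this subsequence identifies the limits as those in \eqref{eq:structure} with $w=1$ and $k=0$. Theorem \ref{thm:main} extends \eqref{eq:structure} to all $w$ and $k$. The same applies to $Q_n$, and Theorem \ref{thm:structure} follows.
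\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:limit}]
The limits follow from Theorem \ref{thm:structure}, since $\cO[p](\infty)=1/\Lambda(\E)$. On $A_2$ we have $p^*=1-p$, so \eqref{eq:sides} with $f=-p\log p$ gives
\[
\log\Lambda(\E)=\int_{A_2}\big(-p\log p-(1-p)\log(1-p)\big)\,dm.
\]
The integrand lies in $(0,\log2]$ and equals $\log2$ only where $p=1/2$.
\end{proof}

We close this section by allowing negative exponents, so that all of Theorem \ref{thm:bernstein} is covered.

\begin{corollary}
Let $w(z)=w_0(z)\prod_{j=1}^l|z-z_j|^{s_j}$, where the $z_j\in\E$ are distinct, $s_j\in\bbR$, and $w_0$ is admissible and bounded away from zero. Set $w(z_j)=0$ when $s_j<0$. Then $\cW_n(\E,w)\sim S(w)\cW_n(\E)$.
\end{corollary}

\begin{proof}
Let $q=\prod_{s_j<0}(z-z_j)^{\lceil-s_j\rceil}$ and $d=\deg q$. As $\E$ has no isolated points, $w|P|$ is bounded if and only if $q$ divides $P$. Hence $\cW_n(\E,w)=\cW_{n-d}(\E,w|q|)$. The weight $w|q|$ is admissible, and $S(|q|)=1$ because the equilibrium potential vanishes on $\E$. Now use both parts of \eqref{eq:main-norms}.
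\end{proof}

\section{What about the remaining continua?}\label{sec:remaining}

Corollary \ref{cor:limit} leaves out the continua with $m(B)>0$. Keeping the definition of $\Lambda(\E)$, we can say the following about them.

\begin{proposition}
For every continuum $\E$, the limit points of $\cW_n(\E)$ form a closed subinterval of $[\Lambda(\E),c^{-m(B)}\Lambda(\E)]$. There is a closed Jordan domain for which this subinterval contains $[6/5,5/4]$.
\end{proposition}

\begin{proof}
The bounds follow from Theorem \ref{thm:structure}. By \eqref{eq:main-norms} and \eqref{eq:apriori}, $\cW_{n+1}(\E)-\cW_n(\E)\to0$, so the set of limit points is connected.

Let $\E$ be the filled Julia set of $f(z)=z^2-6/25$. It has capacity $1$, and it is a closed Jordan domain because $f$ has the attracting fixed point $-1/5$. Since $f^{-1}(\E)=\E$, we have $T_{2n}=T_n\circ f$ by \cite{KB}, and so $\cW_{2n}(\E)=\cW_n(\E)$. The point $\beta=6/5$ is fixed by $f$, and all points with $|z|>\beta$ escape to infinity. As $\pm\beta\in\E$, this gives $\cW_1(\E)=6/5$.

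With $\alpha=\sqrt{24}/5$ we have $f(\pm i\alpha)=-\beta$. Thus $\E$ contains the four zeros $z_j$ of $q(z)=(z^2-\beta^2)(z^2+\alpha^2)$. Lagrange interpolation gives $\sum_jT_3(z_j)/q'(z_j)=1$, whence
\[
\cW_3(\E)\ge\Big(\sum_j\frac1{|q'(z_j)|}\Big)^{-1}=\frac{\alpha^2+\beta^2}{1/\alpha+1/\beta}>\frac54.
\]
Both $\cW_1(\E)$ and $\cW_3(\E)$ are limit points.
\end{proof}

That quadratic Julia sets can violate Faber's limit $1$ is already noted in \cite{rubin}. Two examples from \cite{CER} mark further limits of Theorem \ref{thm:main}. First, connectedness is needed: for a disconnected quadratic preimage of an interval, the Widom factors of even and odd index have different limits. Second, the convergence is not uniform in $\E$: for the stars $\{z:z^l\in[-2,2]\}$ one has $\cW_{2l}=2$, whereas $\cW_{2l-1}\to4$ as $l\to\infty$.

Our argument gives no formula for $\rho$ on $B$. Nor does it cover weights that merely satisfy Szeg\H{o}'s condition $\log w\in L^1(\omega)$.

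\section{Appendix}

Here we prove Lemma \ref{lem:pieces}. Length means one-dimensional Hausdorff measure. We use four known results.

\begin{theorem}[Makarov \cite{makarov}, Pommerenke \cite{pommerenke86}]\label{thm:compression}
There is a Borel set $Z$ of zero length such that $\Psi(\xi)\in Z$ for almost every $\xi\in B$.
\end{theorem}

See also \cite[Chapter 6]{pommerenke92}. The next inequality is the main tool of Bishop, Carleson, Garnett and Jones in \cite{BCGJ}.

\begin{theorem}[Beurling]\label{thm:beurling}
Let $U_1,U_2\subset\overline{\bbC}$ be disjoint simply connected domains with bounded boundaries, and let $\omega_1,\omega_2$ be their harmonic measures at fixed base points. Then $\omega_1(D)\omega_2(D)=O(r^2)$, uniformly for disks $D$ of radius $r$ centered on $\partial U_1\cap\partial U_2$.
\end{theorem}

We recall the reason. Let $\theta_j(s)$ be the angular measure of $U_j$ on the circle of radius $s$ concentric with $D$. For a small fixed $r_0$, the Ahlfors--Beurling estimate \cite[Chapter IV]{GM} bounds $\omega_j(D)$ by a constant times $\exp\{-\pi\int_r^{r_0}ds/(s\theta_j(s))\}$. Since $\theta_1+\theta_2\le2\pi$, we have $1/\theta_1+1/\theta_2\ge2/\pi$.

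Let $V_1,V_2,\dotsc$ be the components of the interior of $\bbC\setminus\Omega$, if there are any. They are simply connected.

\begin{theorem}[E.\;Bishop \cite{bishop60}; see also {\cite[Chapter II]{gamelin}}]\label{thm:annihilate}
A measure on $\partial\Omega$ that annihilates all polynomials vanishes on every Borel set whose harmonic measure in each $V_j$ is zero.
\end{theorem}

\begin{theorem}[E.\;Bishop \cite{bishop62}]\label{thm:rudin}
Let $\mathcal B$ be a closed subspace of $C(\E)$ and let $Y\subset\E$ be compact. Suppose that $|\sigma|(Y)=0$ for every measure $\sigma$ annihilating $\mathcal B$. If $v\in C(\E)$ is positive and $h\in C(Y)$ satisfies $|h|<v$, then $h$ has an extension $\tilde h\in\mathcal B$ with $|\tilde h|<v$ on $\E$.
\end{theorem}

\begin{proof}[Proof of Lemma \ref{lem:pieces}]
We begin with the cone points. For $\xi\in A$, locally uniformly in $\Re x>0$,
\begin{equation}\label{eq:angular}
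\Psi(\xi e^{\varepsilon x})=\Psi(\xi)+\varepsilon b(\xi)x+o(\varepsilon)\qquad\text{as }\varepsilon\downarrow0.
\end{equation}
By Rouch\'e's theorem, for fixed $x$ and small $\varepsilon$ the point $\Psi(\xi)+\varepsilon b(\xi)x$ has a preimage close to $\xi$. As $\Psi$ is univalent, distinct points of $A$ with the same image must give disjoint half-planes $\{b(\xi)x:\Re x>0\}$. So $\xi^*$ is unique, and $b(\xi^*)/b(\xi)<0$.

The set $A$ is the union over $j$ of the sets on which $|\Psi(\xi e^{\varepsilon x})-\Psi(\xi)|\le j\varepsilon$ for all $\varepsilon<1/j$ and $x\in\{1,1+i\}$. The identity
\begin{equation}\label{eq:identity}
\xi e^{\varepsilon(1+i)}=(\xi e^{i\varepsilon})e^{\varepsilon}
\end{equation}
shows that $\Psi$ is locally Lipschitz on each of these sets. Hence $\Psi$ maps null subsets of $A$ to sets of zero length.

By the theorems of Egorov and Lusin, almost all of $A$ is covered by disjoint compact sets $Y_j\subset A$ on which $\Psi$, $b$ and $p$ are continuous and \eqref{eq:angular} is uniform. Using \eqref{eq:identity} again, we get $\Psi(\xi e^{is})=\Psi(\xi)+isb(\xi)+o(s)$ uniformly on $Y_j$. Taking the $Y_j$ of small enough diameter, we may assume that $\Psi$ is bi-Lipschitz on each of them. Thus (b) holds on $Y_j$. By the area formula, the image of $m|_A$ under $\Psi$ is absolutely continuous with respect to length. Its density at $z=\Psi(\xi)$ is
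\begin{equation}\label{eq:length-density}
\frac1{2\pi}\sum_{\eta\in A,\ \Psi(\eta)=z}\frac1{|b(\eta)|}=\frac1{2\pi p(\xi)|b(\xi)|}.
\end{equation}
In particular, $\xi\mapsto\xi^*$ preserves null sets, and $\Psi(\xi)\notin Z$ for almost every $\xi\in A$. Together with Theorem \ref{thm:compression}, this also shows that $m(B)=0$ if and only if $\omega$ is absolutely continuous with respect to length.

As pieces in $A$ we take the compact sets $X\subset Y_j\setminus\Psi^{-1}(Z)$ which either miss $A_2$, or lie in $A_2$ and satisfy $X^*\subset Y_l$ for some $l$. Countably many of them cover almost all of $A$. Property (a) follows from \eqref{eq:length-density} and Theorem \ref{thm:compression}. For (c), write $(\xi e^{is})^*=\xi^*e^{is'}$. Then $s'=O(s)$ and $sb(\xi)=s'b(\xi^*)+o(s)$, so
\[
s'-s=-s\big(1+|b(\xi)/b(\xi^*)|\big)+o(s)=-s/p(\xi)+o(s).
\]

We turn to the twist points. In the setting of Theorem \ref{thm:beurling}, the minimum of the measures $\omega_1$ and $\omega_2$ gives mass $O(r)$ to disks of radius $r$. It therefore vanishes on $Z$, which means that
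\begin{equation}\label{eq:singular}
\omega_1|_Z\perp\omega_2.
\end{equation}
First take $U_1=\Omega$ and $U_2=V_j$. After removing an $\omega$-null set from $Z$, we may then assume that $Z$ has harmonic measure zero in every $V_j$.

Next let $I_1,I_2\subset\T$ be disjoint open arcs whose endpoints have rational arguments, and take
\[
U_j=\Psi\big(\{r\xi:1<r<2,\ \xi\in I_j\}\big).
\]
By conformal invariance, the image of $m|_{I_j}$ under $\Psi$ is absolutely continuous with respect to $\omega_j$. By \eqref{eq:singular}, the images of $m|_{I_1\cap B}$ and $m|_{I_2\cap B}$ are mutually singular. There are only countably many such pairs of arcs. Hence $B$ has a subset $B_0$ of full measure that $\Psi$ maps injectively into $Z$.

As pieces in $B$ we take the compact sets $X\subset B_0$ on which $\Psi$ is continuous. By Lusin's theorem, countably many of them cover almost all of $B$. Since $\Psi^{-1}(\Psi(X))$ differs from $X$ by a null set, (a) holds. To prove (d), let $\sigma$ be a measure on $\E$ that annihilates all polynomials. Replace its part in each $V_j$ by the balayage of that part onto $\partial V_j$. The new measure lives on $\partial\Omega$ and still annihilates all polynomials. It agrees with $\sigma$ on subsets of $\Psi(X)$, because $\Psi(X)\subset Z\cap\partial\Omega$. Theorem \ref{thm:annihilate} gives $|\sigma|(\Psi(X))=0$. Now (d) follows from Theorem \ref{thm:rudin}, applied to the closure of the polynomials in $C(\E)$.

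It remains to prove \eqref{eq:sides}. For any piece $X$, the set $\Psi^{-1}(\Psi(X))$ agrees with $X\cup(X\cap A_2)^*$ up to a null set. So for $f$ supported on a piece, \eqref{eq:sides} is a restatement of (a). The general case follows by summation, since $\xi\mapsto\xi^*$ preserves null sets.
\end{proof}

\end{document}
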